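\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Mthm}[thm]{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Pb}{\mathbb P}
\newcommand{\Cb}{\mathbb C}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Fb}{\mathbb F}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Qbar}{\overline{\Qb}}
\newcommand{\nn}{\mathfrak n}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\hh}{\widehat h}
\newcommand{\db}{\bar\partial}
\newcommand{\I}{\mathrm I}
\DeclareMathOperator{\MW}{MW}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\title[A power saving for Mordell--Weil ranks]{A power saving for Mordell--Weil ranks of elliptic surfaces via adelic energy}
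\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S\to\Pb^1$ be a non-constant Jacobian elliptic surface over $\Qbar$. Let $N$ be the degree of its conductor, let $h$ be the total Weil height of the conductor divisor, and let $r$ be its geometric Mordell--Weil rank. We prove that
\[
r\,\log\frac{r}{C\,N^{23/24}}\le h
\]
for an absolute constant $C$. There is no hypothesis on the $j$-invariant, the fibre types, the field of definition, or the primes of bad reduction. Thus the rank is $O(N/\log N)$ when the singular fibres lie over points of bounded height, and the Hodge bound improves by a power of $N$ when the height is small. The proof averages a quartic adelic identity over a Gaussian vector in the Mordell--Weil space. The finite places contribute sums of squares, and the holomorphic two-forms force a term of order $N\log N$ at the archimedean places.
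\end{abstract}

\maketitle

\section{Introduction}

Hodge theory allows a Jacobian elliptic surface of Faltings height $n$ over $\Pb^1_{\Cb}$ to carry $10n-2$ independent sections. Park \cite{Park} proved that rank at least $r$ occurs on an analytically dense subset of moduli whenever $r(n-1)\le10n-2$. For $n\ge10$ this range ends at $r=10$. Above it only special examples are known, such as Shioda's surface of rank $68$ \cite{Shioda} and a recent surface of rank $76$ \cite{R76}, while the general upper bound still grows linearly with $n$. We show that the rank lies far below the Hodge bound unless the singular fibres lie over points of large arithmetic height.

Throughout, $\pi\colon S\to\Pb^1$ is a relatively minimal elliptic surface over $\Qbar$ with a zero section and Faltings height $n=\chi(\mathcal O_S)\ge1$. We write $E$ for its generic fibre and
\[
r=\rk\MW(S/\Pb^1)=\rk E(\Qbar(t))=\rk E(\Cb(t)).
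\]
Let $\Sigma\subset\Pb^1(\Qbar)$ be the set of points with singular fibre. For $c\in\Sigma$, put $f_c=1$ if the fibre is multiplicative and $f_c=2$ if it is additive. The conductor divisor, its degree, and its height are
\[
\nn=\sum_{c\in\Sigma}f_c[c],\qquad N=\sum_{c\in\Sigma}f_c\le12n,\qquad h(\nn)=\sum_{c\in\Sigma}f_c\,h(c),
\]
where $h(c)$ is the absolute logarithmic Weil height. The Hodge bound reads $r\le N-2n-2$; see \cite{SS} for background. It equals $10n-2$ when every singular fibre has type $\I_1$.

\begin{Mthm}\label{thm:main}
There is an absolute constant $C$ such that every Jacobian elliptic surface over $\Pb^1_{\Qbar}$ with $n\ge1$ and $r\ge1$ satisfies
\[
r\,\log\frac{r}{C\,N^{23/24}}\le h(\nn).
\]
\end{Mthm}

Only the positions of the singular fibres enter this inequality, and one may use any coordinate on the base. We record some more explicit forms.

\begin{cor}\label{cor:bounds}
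The following hold with absolute implied constants.
\begin{enumerate}[\normalfont(1)]
\item One has $r\ll N^{24/25}+h(\nn)/\log N$.
\item If $h(\nn)\le BN$ with $B\ge1$, then $r\ll BN/\log N$.
\item Let $y^2=x^3+a_4(t)x+a_6(t)$ be a minimal Weierstrass equation, and let $h(a)$ be the affine Weil height of the tuple of coefficients of $a_4$ and $a_6$. Then $r\ll n^{23/24}+h(a)$.
\end{enumerate}
\end{cor}

For example, (3) gives $r\ll n^{23/24}$ for all equations with integer coefficients of size at most $\exp(n^{23/24})$. By (2), in a sequence of surfaces whose ranks grow linearly with $N$, the singular points have average height $\gg\log N$.

The theorem applies well in towers, where the conductor grows and the heights of the singular points stay bounded.

\begin{cor}\label{cor:towers}
Suppose that $S$ is not isotrivial.
\begin{enumerate}[\normalfont(1)]
\item Let $g\in\Qbar(t)$ have degree $e\ge2$. The pullback of $S$ by the $k$-th iterate of $g$ has Mordell--Weil rank $O_{S,g}(e^k/k)$.
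\item If a character of exact order $d$ occurs in $E(\Qbar(t^{1/d}))\otimes\Cb$, then $d\ll N^{24}+h(\nn)$, with an absolute implied constant.
\end{enumerate}
\end{cor}

We now describe the proof. By DeMarco--Mavraki \cite{DM}, a section determines a canonical measure on the base at every place of a number field. The points of $\Sigma$ have height zero for these measures. This gives an identity of degree four on $\MW(S/\Pb^1)\otimes\Rb$. We average it over a Gaussian vector, so the sizes of the generators play no role. After adding two instances of the product formula, we obtain local quantities $I_v$ whose weighted sum is at most $4Nh(\nn)/(r+2)$.

At a finite place we show that $I_v\ge0$, up to an error $O(N)$ above $2$ and $3$. On discs where $E$ is a Tate curve, the contribution is an explicit sum of squares. On other discs we use a local descent bound. At an archimedean place we compare the Mordell--Weil space with the space of all harmonic forms with values in the first homology of the fibres. For the full space, a Green kernel computes the energy exactly. Sections have type $(1,1)$, so the holomorphic two-forms are left over, and their energy has order at least $n\log n$.

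Over a fixed finite field, Brumer \cite[Prop.~6.9]{Brumer} bounds the arithmetic rank by $O(N/\log N)$. Silverman \cite[Conj.~4]{Sil04} conjectured the same bound for $\rk E(K(t))$ when $K$ is a fixed number field and $E$ is not isotrivial; see Gillibert--Levin \cite{GL} for bounds obtained by descent. Corollary~\ref{cor:bounds}(2) gives this estimate for the larger geometric rank, uniformly in $K$, when the singular points have bounded average height. Dolce--Tropeano \cite{DT} proved that ranks are bounded in abelian towers, and in particular in the Kummer tower, using crystalline Frobenius. Corollary~\ref{cor:towers}(2) is a quantitative form of their Kummer statement for elliptic curves over $\Qbar(t)$, obtained by a different method.

Several ingredients have precedents. The adelic energy formalism is that of Favre--Rivera-Letelier \cite{FRL}. The moment formulas of Subsection~\ref{subsec:split} are local arithmetic analogues of the abelian anomaly equations of F-theory, which bound Mordell--Weil ranks of Calabi--Yau threefolds \cite{PT,MP}. The archimedean energies are analogues of the Zhang--Kawazumi invariant \cite{Zhang}, which de Jong \cite{dJ} related to the energy of the Weierstrass points of a hyperelliptic curve. Proposition~\ref{prop:green}(2) is a twisted form of Suita's identity between capacity and the Bergman kernel \cite{Suita}. The osculating flag argument of Lemma~\ref{lem:flags} appears in Wilms's lower bound for the Zhang--Kawazumi invariant \cite{Wilms}.

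\begin{rmk}
The archimedean places are essential. Over $\overline\Fb_p(t)$, Ulmer's non-isotrivial curves \cite{Ulmer} have rank $N-4$ for arbitrarily large $N$. We do not decide whether ranks over $\Cb(t)$ are bounded, and we do not know how to remove $h(\nn)$ from Theorem~\ref{thm:main}. The exponent $23/24$ has not been optimized.
\end{rmk}

\subsection{Outline of the paper}

Section~\ref{sec:global} defines the local quantities $I_v$ and bounds their sum. Section~\ref{sec:local} bounds each of them from below. Subsections~\ref{subsec:split} and~\ref{subsec:descent} treat the finite places, and Subsections~\ref{subsec:green} and~\ref{subsec:arch} treat the archimedean places. Subsection~\ref{subsec:proofs} proves Theorem~\ref{thm:main} and its corollaries. The letter $C$ denotes a positive absolute constant that may change between occurrences.

\section{Canonical measures and adelic energies}\label{sec:global}

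Fix a number field $K$ over which $S$, its sections, and the points of $\Sigma$ are defined. We enlarge $K$ when convenient. Absolute values extend the usual ones on $\Qb$, and $n_v=[K_v:\Qb_v]/[K:\Qb]$. Put $W=\MW(S/\Pb^1)\otimes\Rb$. The canonical height $\hh$, normalized as in \cite{DM,Park}, is a positive-definite quadratic form on $W$.

\subsection{The height of a singular point}

At a place $v$ we work on the Riemann sphere or on the Berkovich projective line over $\Cb_v$. Let $\sigma_v$ be the uniform probability measure on the unit circle or the unit mass at the Gauss point, respectively. Put
\[
G_v(x,y)=-\log|x-y|_v+\log^+|x|_v+\log^+|y|_v,
\qquad
\langle\mu,\mu'\rangle_v=\iint G_v\,d\mu\,d\mu',
\]
with the usual extension of $G_v$ to $\infty$ and to the Berkovich line. Then $\langle\,\cdot\,,\sigma_v\rangle_v=0$, and the pairing is positive semidefinite on signed measures of finite energy \cite{FRL}. For distinct $x,y\in\Pb^1(K)$, the product formula gives
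\begin{equation}\label{eq:product}
\sum_vn_vG_v(x,y)=h(x)+h(y).
\end{equation}

Let $\lambda_v$ be the N\'eron local height on the fibres, and let $\lambda_c$ be the local height of $E$ at the place $c$ of the function field \cite[Ch.~VI]{Sil94}. We use the following result, which builds on work of Tate and Silverman.

\begin{thm}[{\cite[Thm.~1.1, \S3.3 and \S4]{DM}}]\label{thm:DM}
Let $P$ be a section with $\hh(P)\ne0$. The functions $t\mapsto\lambda_v(P_t)$ define a continuous semipositive adelic metric on the $\Qb$-divisor $\sum_c\lambda_c(P)[c]$. This divisor has degree $\hh(P)$, and the arithmetic self-intersection is zero.
\end{thm}

The curvature $\mu_{P,v}$ is a positive measure of mass $\hh(P)$ with continuous potential. It is the Laplacian of $\lambda_v(P_t)$ away from finitely many classical points, and it equals $\hh(P)\sigma_v$ for almost all $v$. By the quasi-parallelogram law it is quadratic in $P$. We therefore obtain positive measures $\mu_{\gamma,v}$ for all $\gamma\in W$.

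\begin{lem}\label{lem:cusp}
For every $\gamma\in W$ and every $c\in\Sigma$,
\[
\sum_vn_v\Bigl(\langle\mu_{\gamma,v},\mu_{\gamma,v}\rangle_v-2\hh(\gamma)\langle\mu_{\gamma,v},[c]\rangle_v\Bigr)=-2\hh(\gamma)^2h(c).
\]
\end{lem}

\begin{proof}
Both sides are polynomials in $\gamma$, so we may take $\gamma=P$ to be a non-torsion section. The height function of the metric in Theorem~\ref{thm:DM} has the form
\[
h_P(x)=\hh(P)h(x)-\sum_vn_v\langle\mu_{P,v},[x]\rangle_v+a
\]
for a constant $a$. Its self-intersection is $2\hh(P)a-\sum_vn_v\langle\mu_{P,v},\mu_{P,v}\rangle_v$, and this vanishes. The assertion is therefore equivalent to $h_P(c)=0$. If $u$ is a uniformizer at $c$, then
\[
h_P(c)=\sum_vn_v\lim_{t\to c}\bigl(\lambda_v(P_t)+\lambda_c(P)\log|u(t)|_v\bigr).
\]
By homogeneity we may assume that $P$ meets the identity component over $c$.

Suppose that the fibre is multiplicative. The Tate parameter $q$ and the Tate coordinate $\zeta$ of $P$ are power series in $u$ with algebraic coefficients, convergent near $c$ at every place, and $\zeta(c)\ne0$. The product expansion of $\lambda_v$ gives
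\[
\lambda_v(P_t)=-\tfrac1{12}\log|q|_v-\tfrac12\log|\zeta+\zeta^{-1}-2|_v+o(1)\qquad(t\to c).
\]
The product formula for the two leading coefficients gives $h_P(c)=0$.

If the fibre is additive, adjoin $u^{1/12}$. The fibre becomes semistable, and $P$ passes through its origin. If it is now multiplicative, the preceding calculation applies. If it is smooth, a minimal equation gives
\[
\lambda_v(P_t)=-\log|(x/y)(P_t)|_v-\tfrac1{12}\log|\Delta(t)|_v+o(1),
\]
and the product formula applies again.
\end{proof}

\subsection{Gaussian averages}

From now on, $\gamma$ is a centred Gaussian vector in $W$ whose coordinates in an orthonormal basis are independent with variance $N/(r+2)$. Put
\[
\bar\mu_v=\Ex\,\mu_{\gamma,v},\qquad N'=\Ex\,\hh(\gamma)=\frac{rN}{r+2}.
\]
The variance is chosen so that every quadratic form $Q$ on $W$ satisfies
\begin{equation}\label{eq:variance}
\Ex\bigl(\hh(\gamma)Q(\gamma)\bigr)=N\,\Ex\,Q(\gamma).
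\end{equation}
If the fibre over $c$ has type $\I_m$, define
\[
\vartheta_{c,v}=\lim_{x\to c}\Bigl(\frac1m\log|j(x)|_v-G_v(x,c)\Bigr).
\]
For an additive fibre put $\vartheta_{c,v}=0$. Write $\langle\nn,\nn\rangle'_v=\sum_{c\ne c'}f_cf_{c'}G_v(c,c')$, and set
\begin{equation}\label{eq:Iv}
I_v=\Ex\langle\mu_{\gamma,v},\mu_{\gamma,v}\rangle_v-2\langle\bar\mu_v,\nn\rangle_v+\langle\nn,\nn\rangle'_v+\sum_{c\in\Sigma}\vartheta_{c,v}.
\end{equation}
This vanishes for almost all $v$.

\begin{prop}\label{prop:global}
One has $\sum_vn_vI_v\le4Nh(\nn)/(r+2)$.
\end{prop}

\begin{proof}
Multiply the identity of Lemma~\ref{lem:cusp} by $f_c/N$, sum over $c$, and take expectations. By \eqref{eq:variance}, the first two terms of \eqref{eq:Iv} contribute $-2N'h(\nn)$ to the sum. By \eqref{eq:product}, the third contributes at most $2Nh(\nn)$. At a multiplicative point, the product formula for the leading coefficient of $j$ gives $\sum_vn_v\vartheta_{c,v}=-2h(c)\le0$. Finally, $2(N-N')=4N/(r+2)$.
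\end{proof}

\section{Local inequalities and the bound for the rank}\label{sec:local}

We bound $I_v$ from below at each place, and omit $v$ from the notation where possible.

\subsection{Split discs}\label{subsec:split}

Let $v$ lie over a prime $p$. Root the Berkovich line at the Gauss point, and let $T$ be the union of the paths from the root to $\Sigma$. For a non-classical point $x\in T$ other than the root, let $d(x)$ be its distance from the root, and let $D_x$ be the closed disc of points below $x$. Derivatives on $T$ are taken away from the root. Put
\[
N_x=\nn(D_x),\qquad X_x=\mu_\gamma(D_x).
\]
Thus $X_x$ is a positive-semidefinite quadratic form in $\gamma$. Let $M_x$ be the number of multiplicative points in $D_x$, so that $\sum_{c\in D_x}f_c^2=2N_x-M_x$.

The value $G(a,b)$ is the length of the common part of the paths from the root to $a$ and to $b$. Discarding the non-negative energy outside $T$, we obtain
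\begin{equation}\label{eq:tree}
I_v\ge\int_T\bigl(\Ex(X_x-N_x)^2-2N_x+M_x\bigr)\,dx+\sum_c\vartheta_c.
\end{equation}
Call $D_x$ \emph{split} if $E$ is isomorphic over $D_x$ to a Tate curve $\mathbb G_m/q^{\Zb}$, where $q$ is analytic and $|q|<1$. A split disc contains no additive point, and its subdiscs are split. Every multiplicative point lies in a split disc.

\begin{lem}\label{lem:split}
If $z\in T$ and $D_z$ is split, then
\[
\int_{T\cap D_z}\bigl(\Ex(X_x-N_x)^2-N_x\bigr)\,dx+\sum_{c\in\Sigma\cap D_z}\bigl(\vartheta_c+d(z)\bigr)\ge0.
\]
\end{lem}

\begin{proof}
Let $c_i$, $i\ge1$, be the points of $\Sigma\cap D_z$, with fibres of type $\I_{m_i}$. Put $g_i=G(\,\cdot\,,c_i)-d(z)$ and $g_{ik}=g_i(c_k)$. On $D_z$,
\[
y:=\log|j|=-\log|q|=y_0+\sum_im_ig_i,\qquad y_0>0.
\]
Consequently
\begin{equation}\label{eq:theta}
\vartheta_{c_i}+d(z)=\frac1{m_i}\Bigl(y_0+\sum_{k\ne i}m_kg_{ik}\Bigr).
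\end{equation}

The space $D_z\smallsetminus\Sigma$ is simply connected, so a section lifts to a meromorphic function $\zeta$ on $D_z$ whose zeros and poles lie in $\Sigma$. Write
\[
-\log|\zeta|=y\beta=y_0b_0+\sum_im_ib_ig_i.
\]
Choosing lifts for a basis of $W$ makes the real numbers $b_0,b_1,\ldots$ linear in $\gamma$. The N\'eron function differs from $y\beta^2/2$ by a combination of logarithms of absolute values of meromorphic functions \cite[Thm.~VI.4.2]{Sil94}. Hence, below $z$, the function
\[
F=y_0(b_0-\beta)^2+\sum_im_ig_i(b_i-\beta)^2=y_0b_0^2+\sum_im_ib_i^2g_i-y\beta^2
\]
has Laplacian $-2\mu_\gamma$. It vanishes at $z$. Along the path to $c_i$ we have $b_i-\beta=O(1/y)$, so $F$ is bounded. Put $B_a=\sum_im_ig_i'(b_i-\beta)^a$. Then $2X_x=F'=B_2$, and
\begin{equation}\label{eq:second}
2\int X_xN_x\,dx=\sum_iF(c_i)=y_0\sum_i(b_i-b_0)^2+\sum_{i\ne k}m_kg_{ik}(b_i-b_k)^2.
\end{equation}

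On each edge, $B_0=y'$, $B_1=y\beta'$, and $B_4'=-4\beta'B_3$. Therefore
\[
\sum_{i,k}m_im_kg_i'g_k'(b_i-b_k)^4=2B_0B_4-8B_1B_3+6B_2^2=2(yB_4)'+24X_x^2.
\]
The quantity $yB_4$ is additive at branch points and tends to zero at each $c_i$. Integration gives
\begin{equation}\label{eq:fourth}
24\int X_x^2\,dx=2y_0\sum_im_i(b_i-b_0)^4+\sum_{i\ne k}m_im_kg_{ik}(b_i-b_k)^4.
\end{equation}

Put $s_{ik}=\frac12\Ex(b_i-b_k)^2$, so that $\Ex(b_i-b_k)^4=12s_{ik}^2$. We also have $\int(N_x^2-N_x)\,dx=\sum_{i\ne k}g_{ik}$. By \eqref{eq:theta}, \eqref{eq:second}, and \eqref{eq:fourth}, the expression in the lemma equals
\[
y_0\sum_i\frac{(m_is_{i0}-1)^2}{m_i}+\sum_{i<k}g_{ik}\frac{(m_im_ks_{ik}-m_i-m_k)^2}{m_im_k}\ge0.\qedhere
\]
\end{proof}

\subsection{Descent on the remaining discs}\label{subsec:descent}

On a disc that is not split, we bound the rank of the quadratic form $X_x$.

\begin{lem}\label{lem:rank}
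There is a continuous piecewise linear function $\delta$ on $T$, with $|\delta|\le C\log|6|_v^{-1}$, such that
\[
\rk X_x\le N_x-2+\delta'(x)
\]
for almost every $x\in T$ for which $D_x$ is not split.
\end{lem}

\begin{proof}
Put $\ell=2$ if $p\ne2$, and $\ell=3$ if $p=2$. The forms $X_x$ are monotone along an edge, hence continuous almost everywhere, and rank is lower semicontinuous. It is therefore enough to treat points $x$ of type $2$ outside a discrete set. Let $D$ be an open disc slightly larger than $D_x$, and put $k=\#(\Sigma\cap D)$. Let $\cE$ be the identity component of the N\'eron model, and let $A=\cE(D)$ be its group of analytic sections.

\smallskip
\emph{Step 1: the Euler characteristic.} Let $Y\to\Pb^1$ be a cover of degree $e$, \'etale outside $\Sigma$, whose monodromy group has order dividing $24$. For $x'\in Y$ above $x$, let $e_{x'}$ be the local degree and $\mathfrak d(x')$ the absolute value of the different. By \cite{CTT}, the function $\mathfrak d$ is piecewise monomial and satisfies $|e_{x'}|_v\le\mathfrak d(x')\le1$. Thus
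\[
\delta_Y(x)=\sum_{x'\mapsto x}e_{x'}\log\mathfrak d(x')
\]
is continuous and piecewise linear, and $|\delta_Y|\le e\log|24|_v^{-1}$. The genus formula for wide open domains \cite[Thm.~6.2.7]{CTT} says that the preimage of $D\smallsetminus\Sigma$ has Euler characteristic
\[
e(1-k)-\delta_Y'(x).
\]
Here a wide open curve of genus $g$ with $b$ ends has Euler characteristic $2-2g-b$. Since $\ell\ne p$, this is also its Euler characteristic in \'etale cohomology \cite{Ber} with coefficients in $\Fb_\ell$.

If $\ell=2$, the permutation sheaf of the cover $Y_3$ of non-zero $2$-torsion points is $\Fb_2\oplus E[2]$. We put $\delta=\delta_{Y_3}$. If $\ell=3$, let $Y_8$ be the cover of non-zero $3$-torsion points and $Y_4=Y_8/\pm1$. The odd part of the permutation sheaf of $Y_8$ is an extension of $E[3]$ by $E[3]$. We put $\delta=\frac12(\delta_{Y_8}-\delta_{Y_4})$. In both cases,
\[
\chi(D\smallsetminus\Sigma,E[\ell])=2(1-k)-\delta'(x).
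\]
The stalk of $\cE[\ell]$ at $c$ has dimension $2-f_c$, so $\chi(D,\cE[\ell])=2-N_x-\delta'(x)$. There is no $H^2$ on $D$. The Kummer sequence now gives
\begin{equation}\label{eq:kummer}
\dim A/\ell A-\dim A[\ell]\le N_x-2+\delta'(x).
\end{equation}

\smallskip
\emph{Step 2: the $\ell$-primary torsion of $A$ is finite.} If $D_x$ contains an additive point, then $A$ is torsion-free. Otherwise $D_x$ contains a pole of $j$. If it also contains a point with $|j|\le1$, then $j(D_x)$ contains the Gauss point. At a preimage of that point, $E$ has potentially good reduction, and the reduction is a non-isotrivial elliptic curve over a function field over $\overline\Fb_p$. Such a curve has finite torsion, and reduction is injective on $\ell$-primary torsion. In the remaining case, $E$ is a non-trivial quadratic twist of a Tate curve over $D_x$. The torsion of $A$ then lies in the twisted roots of unity and has order at most two.

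It follows that the left side of \eqref{eq:kummer} is the dimension of $(A/A_{\rm tors})\otimes\Fb_\ell$.

\smallskip
\emph{Step 3: bounded denominators.} For $0\ne P\in A$, let $X(P)$ be the sum of $\sum_{t\in D_x(\Cb_v)}\lambda_t(P)$ and the outward slope of $\lambda_v(P)$ at $x$. By the quasi-parallelogram law and the argument principle, $X$ is a quadratic form on $A$. It agrees with $X_x$ on algebraic sections. We claim that its values are rational with bounded denominator.

Each $\lambda_t(P)$ lies in $\frac1{12}\Zb$. Put $y=\log^+|j|$. Where $y>0$, let $w\in[0,y/2]$ be the distance from $\log|\zeta|$ to $y\Zb$, where $\zeta$ is a Tate coordinate of $P$; elsewhere put $w=0$. The function $w$ is continuous and piecewise linear with half-integral slopes. If $\psi_\ell$ is the $\ell$-division polynomial, the formulas of \cite[\S VI.4]{Sil94} give
\[
\lambda_v(P)=\log^+\frac{|\psi_\ell(P)|^{1/(\ell^2-1)}}{\max(|c_4|^3,|\Delta|)^{1/12}}+\frac{w^2}{2y}-\frac w2+\frac y{12},
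\]
where $w^2/y=0$ if $y=0$. The slopes of the first term have bounded denominator. We may assume that either $y$ vanishes near $x$ or $y(x)>0$. In the second case it remains to bound the denominator of $w(x)/y(x)$.

At a point where $y=0$, or where $E$ has non-split multiplicative type over the completed residue field, one has $w\in\{0,y/2\}$. Since $D_x$ is simply connected and is not split, it contains such a point $x_1$ of type $2$. Subdivide $[x_1,x]$ at finitely many points of type $2$, independently of $P$, so that each open piece either consists of such points or is the skeleton of an annulus over which $E$ is a Tate curve. On a piece of the second kind, $P$ lifts to a unit $\zeta$, and $\log|\zeta|$ is linear with integer slope. Hence $w(x)$ lies in the group generated by the lengths of the pieces and the values of $y/2$ at their endpoints. This is a finitely generated subgroup of $\Qb\log p$ independent of $P$, which proves the claim.

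\smallskip
The algebraic sections in $A$ span $W$. If $X_x$ has rank $\rho$, pairing against $\rho$ suitable sections therefore gives a surjection from $A$ onto a lattice of rank $\rho$. By Step~2 and \eqref{eq:kummer}, $\rho\le N_x-2+\delta'(x)$.
\end{proof}

\begin{prop}\label{prop:finite}
At every finite place, $I_v\ge-CN\log|6|_v^{-1}$.
\end{prop}

\begin{proof}
A positive-semidefinite form $X$ of rank $\rho\ge1$ in a Gaussian vector satisfies $\Ex X^2\ge(1+2/\rho)(\Ex X)^2$. Minimizing over $\Ex X$ gives
\[
\Ex(X-N_x)^2\ge\frac{2N_x^2}{\rho+2}\ge4N_x-2(\rho+2),
\]
and this also holds for $\rho=0$. Let $T^\circ\subset T$ be the part on which $D_x$ is not split. By Lemma~\ref{lem:rank}, the integrand in \eqref{eq:tree} is at least $M_x-2\delta'(x)$ almost everywhere on $T^\circ$. Since $T^\circ$ is a union of at most $2N$ segments,
\[
\int_{T^\circ}\delta'\,dx\le CN\log|6|_v^{-1}.
\]
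Also $\int_{T^\circ}M_x\,dx=\sum_cd(z_c)$, where $c$ runs over the multiplicative points and $z_c$ is the point at which the path to $c$ leaves $T^\circ$. Apply Lemma~\ref{lem:split} on each component of $T\smallsetminus T^\circ$, with $z$ tending to its upper end, and substitute in \eqref{eq:tree}.
\end{proof}

\subsection{Harmonic forms and the Green kernel}\label{subsec:green}

Now let $v$ be archimedean, and put $U=\Pb^1(\Cb)\smallsetminus\Sigma$. Let $L$ be the relative Lie algebra over $U$, with the Hermitian metric that gives every fibre area one. Locally $L=\Cb$, the period lattice is $\Zb+\tau\Zb$, and the squared norm of $s$ is $|s|^2/\im\tau$. From now on, absolute values of sections refer to this metric. For $L$-valued one-forms we use the conformally invariant density
\[
|\alpha\,dz+\alpha'\,d\bar z|^2=(|\alpha|^2+|\alpha'|^2)\,d^2z,
\]
and we write $(\eta,\eta')$ for the associated real bilinear density.

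The lattice gives $L$ a real flat connection $\mathbf d$. If $\nabla'+\db$ is the Chern connection, then
\[
\mathbf ds=D's+\db s,\qquad D's=\nabla's+\theta\bar s,\qquad\theta=\frac{d\tau}{2i\im\tau}.
\]
The area form of the fibres is flat, so Stokes' theorem gives $\|D's\|=\|\db s\|$ for compactly supported $s$. Applying this to $s$ and $is$ gives
\begin{equation}\label{eq:energy}
2\|\db s\|^2=\|\nabla's\|^2+\|\db s\|^2+\|\theta\bar s\|^2.
\end{equation}
Put $\square=\db^*\db=D'^*D'$. There are no non-zero flat sections, so \eqref{eq:energy} controls the $L^2$-norm on compact subsets of $U$. Hence $\square$ has a Green kernel. We write it as $\frac2\pi\Gamma(x,y)$, so that $\Gamma(x,y)=-\log|x-y|+R(x)+o(1)$ as $y\to x$ in a unitary frame. Define a continuous function on $U$ by
\[
\varrho(x)=\lim_{y\to x}\bigl(G(x,y)-\Gamma(x,y)\bigr)=2\log^+|x|-R(x).
\]

Let $\cH'$ be the space of square-integrable $L$-valued $(1,0)$-forms orthogonal to all $D's$. Let $\cH''$ be the space of square-integrable $(0,1)$-forms orthogonal to all $\db s$. Then $\cH=\cH'\oplus\cH''$ is the space of harmonic forms. By Zucker's theorem \cite{Zucker}, it is the parabolic cohomology of the local system of periods, so
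\[
\dim_{\Rb}\cH=N-4.
\]
The metric identifies $\cH''$ with the conjugate of $H^{2,0}(S)=H^0(\Pb^1,\mathcal O(n-2))$.

For a section $P$, the form $\eta_P=\mathbf d\log P$ is closed and has type $(1,0)$. The measure $\mu_P$ is the pullback of the flat area form, so $\mu_P=|\eta_P|^2$. We may therefore regard $W$ as a Euclidean subspace of $\cH'$.

Choose a real orthonormal basis $(\eta_a)$ of $\cH$ adapted to the decomposition. Put
\[
M=\bigl((\eta_a,\eta_b)\bigr)_{a,b},\qquad\nu=\tr M.
\]
The density $M(x)$ is positive semidefinite and block diagonal. Its integral is the identity, and $\nu$ has mass $N-4$.

\begin{lem}\label{lem:ends}
Near $c\in\Sigma$, let $w$ be a local coordinate and $Y=-\log|w|$.
\begin{enumerate}[\normalfont(1)]
\item Every $\eta\in\cH$ has pointwise norm $O_S(Y^{-3/2})$ for the metric $|dw/w|$. Moreover, $\Gamma=O_S(1+|G|)$ on $U\times U$.
\item As $x\to c$, the function $2\varrho(x)-f_cG(x,c)+\vartheta_c$ tends to a limit of absolute value at most $C$.
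\item On the unit circle, $\varrho(x)\le\log^+\bigl(1/\operatorname{dist}(x,\Sigma)\bigr)+C$.
\end{enumerate}
\end{lem}

\begin{proof}
We can choose $w$ and a holomorphic frame of $L$ on the punctured disc whose squared norm $H$ depends only on $Y$. For $\I_m$, take $w^m=q$ and $H=1/Y$. For $\I_m^*$ with $m>0$, take $H=e^{-Y}/Y$. In the potentially good case,
\[
H=e^{-2aY}\quad\text{or}\quad H=\frac{e^{-2aY}}{1-e^{-bY}},\qquad a\in\tfrac1{12}\Zb\smallsetminus\Zb,\quad b>0.
\]
Here we use the unit disc model of the upper half-plane, and choose $w$ so that the period map is constant or a power of $w$.

Near $c$, square integrability forces a form in $\cH'$ to be $\mathbf du$ for a bounded holomorphic section $u$. Every term of the Laurent expansion of $u$ contributes an exponentially small form, except for the constant term at a multiplicative fibre, which contributes $O(Y^{-3/2})$. Forms in $\cH''$ decay exponentially.

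The Dirichlet Green kernel on $\{Y>Y_0\}$ separates into Fourier modes. The mode $g(Y)w^{-k}$ has energy proportional to $\int He^{2kY}|g'|^2\,dY$. Suppose that $He^{2kY}$ has exponential rate $2\lambda\ne0$. In a unitary frame, this mode has Green function
\[
\frac{e^{-|\lambda||Y-Y'|}}{2|\lambda|}\left(1+O_S\Bigl(\frac{|Y-Y'|+|\lambda|^{-1}}{\min(Y,Y')}\Bigr)\right)
\]
for large $Y,Y'$. The rate vanishes only for the mode $k=0$ at a multiplicative fibre, whose Green function is
\[
\frac{\min(Y,Y')^2-Y_0^2}{2\sqrt{YY'}}.
\]
The difference between $\Gamma$ and the Dirichlet kernel is a solution of finite energy in each variable, so it is $O_S((YY')^{-1/2})$. Summing the modes proves (1). It also shows that, as $Y\to\infty$,
\[
\lim_{w'\to w}\bigl(\Gamma(w,w')+\log|1-w'/w|\bigr)=
\begin{cases}
Y/2+o(1)&\text{if }f_c=1,\\
\kappa_c+o(1)&\text{if }f_c=2,
\end{cases}
\]
where $\kappa_c$ depends only on the class of the rates $\lambda$ in $\frac1{12}\Zb/\Zb$.

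Put $e_c=\lim_{x\to c}(G(x,c)-Y)$. We obtain $\varrho=e_c+Y/2+o(1)$ in the first case and $\varrho=e_c+Y-\kappa_c+o(1)$ in the second. In the first case $e_c=-\vartheta_c$, because $\log|j|=mY+o(1)$. This proves (2).

For (3), put $d=\min(1,\operatorname{dist}(x,\Sigma))$. On the disc of radius $d$ about $x$, the function $\im\tau$ is positive and harmonic. After rescaling this disc to unit size, Harnack's inequality gives absolute bounds for the derivatives of $\log\im\tau$ on the concentric disc of half the radius. The Dirichlet Green kernel of the smaller disc therefore has regular part at least $\log d-C$ at $x$. The difference between $\Gamma$ and this kernel is positive semidefinite, so $R(x)\ge\log d-C$.
\end{proof}

The function $\varrho$ computes the energies we need, and it is itself a logarithmic potential.

\begin{prop}\label{prop:green}
\leavevmode
\begin{enumerate}[\normalfont(1)]
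\item For $\eta$ in $\cH'$ or in $\cH''$,
\[
\sum_a\bigl\langle(\eta,\eta_a),(\eta,\eta_a)\bigr\rangle=\int\varrho\,|\eta|^2.
\]
\item There is a constant $\kappa\le2\log N+C$ such that $2\varrho(x)=\langle\nn-\nu,[x]\rangle+\kappa$ on $U$. Moreover,
\begin{equation}\label{eq:constant}
\Bigl|\langle\nn,\nn\rangle'-\langle\nn,\nu\rangle+\sum_c\vartheta_c+\kappa N\Bigr|\le CN.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
(1) Adding $u(x)+u(y)$ to the kernel $G$ changes both sides by $2\int u|\eta|^2$. We may therefore choose an affine coordinate with a point of $\Sigma$ at infinity, replace $G$ by $-\log|x-y|$, and replace $\varrho$ by $-R$.

Let $\eta=\alpha\,dz\in\cH'$. The case of $\cH''$ is the same with $\partial$ and $\db$ exchanged. For a smooth real function $\chi$ with compact support in $U$, one has $D'^*(\chi\eta)=-\chi_{\bar z}\alpha$. The component of $\chi\eta$ orthogonal to $\cH$ is $D'\square^{-1}D'^*(\chi\eta)$. Taking its norm gives the identity
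\begin{multline}\label{eq:hodge}
\int k(x,x)|\eta|^2-\sum_a\iint k(x,y)\,(\eta,\eta_a)(x)\,(\eta,\eta_a)(y)\\
=\frac2\pi\operatorname{Re}\iint\partial_x\db_yk(x,y)\;\overline{\alpha(x)}\,\Gamma(x,y)\,\alpha(y)\,d^2x\,d^2y
\end{multline}
for $k(x,y)=\chi(x)\chi(y)$, where the last integrand is written in unitary frames. By polarization and density, it holds for every smooth real symmetric kernel $k$ with compact support.

Take $k=\phi(x)\phi(y)k_\epsilon(x,y)$, where $k_\epsilon=-\frac12\log(|x-y|^2+\epsilon^2)$. Here $\phi$ is a cutoff which passes from $1$ to $0$ on the band $Z\le Y\le2Z$ at each end, with gradient $O(1/Z)$. We have
\[
\frac2\pi\partial_x\db_yk_\epsilon=\frac{\epsilon^2}{\pi(|x-y|^2+\epsilon^2)^2}.
\]
This is an approximate identity, and its integral against $-\log|x-y|$ is exactly $-\log\epsilon=k_\epsilon(x,x)$. The divergent terms of \eqref{eq:hodge} therefore cancel. Letting $\epsilon\to0$ gives
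\[
\sum_a\iint-\log|x-y|\,\phi(x)\phi(y)\,(\eta,\eta_a)(x)\,(\eta,\eta_a)(y)=-\int\phi^2R\,|\eta|^2+\mathrm{Err},
\]
where $\mathrm{Err}$ collects the terms containing derivatives of $\phi$.

Use a metric on $U$ that is cylindrical at the ends, and let $d$ be the distance from $x$ to $y$. On the support of $\phi(x)\phi(y)$, both $\Gamma$ and $\log|x-y|$ are $O_S(Z+\log^+(1/d))$, and the gradient of the latter is $O_S(1+1/d)$. By Lemma~\ref{lem:ends}(1), the form $\eta$ is bounded and integrable, and $\int|d\phi|\,|\eta|=O_S(Z^{-3/2})$. The terms with one derivative of $\phi$ are thus $O_S(Z^{-1/2})$, and the term with two is $O_S(Z^{-1})$. Letting $Z\to\infty$ proves (1).

(2) We first show that $\Delta R\,d^2z+\pi\nu$ is a constant multiple of the pullback by $\tau$ of the hyperbolic area form. Near a point where $d\tau\ne0$, the bundle $L$ is the restriction of the homogeneous bundle on the upper half-plane. Let $\Gamma_0$ be the Green kernel of that bundle. The difference $\Gamma-\Gamma_0$ is a smooth Hermitian kernel annihilated by $\square$ in each variable. Locally it is therefore a smoothly convergent sum of terms $\pm s(x)\overline{s(y)}$ with $\square s=0$.

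The projection onto the harmonic forms is
\[
1-D'\square^{-1}D'^*-\db\,\square^{-1}\db^*.
\]
A term $s(x)\overline{s(y)}$ changes $R$ by $|s|^2$. It changes the trace density $\nu$ of this projection by
\[
-\frac2\pi\bigl(|D's|^2+|D'(is)|^2+2|\db s|^2\bigr)=-\frac4\pi\bigl(|\nabla's|^2+|\theta\bar s|^2+|\db s|^2\bigr).
\]
By the Euler--Lagrange equation of \eqref{eq:energy}, this is $-\frac1\pi\Delta|s|^2\,d^2z$. So $\Delta R\,d^2z+\pi\nu$ is the same for $\Gamma$ as for $\Gamma_0$. For $\Gamma_0$ it is invariant under $\mathrm{SL}_2(\Rb)$, which proves the claim. If $\tau$ is constant, comparison with $-\log|x-y|$ shows that the form is zero.

Since $\nn-\nu$ has mass $4$, it follows that the Laplacian of $2\varrho(x)-\langle\nn-\nu,[x]\rangle$ has constant sign outside a finite set. By Lemma~\ref{lem:ends}, this function extends continuously to the sphere. It is therefore a constant $\kappa$. Integrating against $\sigma$ and using Lemma~\ref{lem:ends}(3) gives
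\[
\kappa=2\int\varrho\,d\sigma\le2\log N+C,
\]
because the points of the circle within distance $d$ of $\Sigma$ have measure at most $CNd$. Finally, let $x\to c$ in Lemma~\ref{lem:ends}(2), multiply by $f_c$, and sum over $c$. Since $f_c\vartheta_c=\vartheta_c$, this gives \eqref{eq:constant}.
\end{proof}

\subsection{The contribution of the holomorphic two-forms}\label{subsec:arch}

For a symmetric kernel $k$ and symmetric operators $A_1,A_2$ on $\cH$, put
\[
\mathcal B_k(A_1,A_2)=\iint k(x,y)\tr\bigl(A_1M(x)A_2M(y)\bigr),\qquad\mathcal B_k(A_1)=\mathcal B_k(A_1,A_1).
\]
Let $\Pi'$ and $\Pi''$ be the projections onto $\cH'$ and $\cH''$. Let $A$ be the covariance of $\gamma$, that is, $N/(r+2)$ times the projection onto $W$. Wick's formula gives
\begin{equation}\label{eq:wick}
\Ex\langle\mu_\gamma,\mu_\gamma\rangle=\langle\bar\mu,\bar\mu\rangle+2\mathcal B_G(A).
\end{equation}
Since $M$ is block diagonal and $W\subset\cH'$, Proposition~\ref{prop:green}(1) gives
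\[
\mathcal B_G(A,\Pi')=\int\varrho\,d\bar\mu,\qquad\mathcal B_G(\Pi')+\mathcal B_G(\Pi'')=\int\varrho\,d\nu.
\]
Consequently,
\begin{equation}\label{eq:complete}
\mathcal B_G(A)=2\int\varrho\,d\bar\mu-\int\varrho\,d\nu+\mathcal B_G(\Pi'')+\mathcal B_G(A-\Pi').
\end{equation}
We estimate the last two terms. The first estimate uses osculating flags as in \cite{Wilms}.

\begin{lem}\label{lem:flags}
One has $\mathcal B_G(\Pi'')\ge\frac1{12}N\log N-CN$.
\end{lem}

\begin{proof}
Put $g=n-1\ge N/12-1$. Since $\mathcal B_G(\Pi'')\ge0$, we may assume $g\ge2$. In a unitary basis of holomorphic two-forms, the block of $M$ on $\cH''$ is the real form of a Hermitian density $M''$ of rank one. Its image traces a rational normal curve in $\Pb^{g-1}$, and $\int M''$ is the identity. We have
\[
\mathcal B_G(\Pi'')=2\sum_{a,b}\bigl\langle M''_{ab},\overline{M''_{ab}}\bigr\rangle.
\]

For $1\le k<g$, let $Q_k(x)$ be the orthogonal projection onto the $k$ dimensional osculating space of this curve. The associated curve in the Grassmannian has degree $k(g-k)$, so
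\[
\int\|\operatorname{grad}Q_k\|^2\,d^2z=4\pi k(g-k)
\]
in the Hilbert--Schmidt norm. The derivative of $Q_k$ only connects the $k$-th and $(k+1)$-st graded pieces of the flag. Hence the gradients of the different $Q_k$ are pointwise orthogonal. Also $\int\tr\bigl(Q_k(M''-\sigma\cdot1)\bigr)=g-k$.

A real signed measure $\lambda$ of mass zero satisfies
\[
\langle\lambda,\lambda\rangle\ge2\int F\,d\lambda-\frac1{2\pi}\int|\operatorname{grad}F|^2\,d^2z
\]
for every smooth $F$. Apply this to the real and imaginary parts of the entries of $M''-\sigma\cdot1$, with $F=\sum_kQ_k/(2k)$. We obtain
\[
\mathcal B_G(\Pi'')\ge\sum_{k=1}^{g-1}\frac{g-k}{k}\ge g\log g-g\ge\frac1{12}N\log N-CN.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:far}
One has $\mathcal B_G(A-\Pi')\ge-2N\log(N/r)-CN$.
\end{lem}

\begin{proof}
Let $[x,y]\le1$ be the chordal distance. Then $G(x,y)=-\log[x,y]-u(x)-u(y)$, where $u(x)=\frac12\log(1+|x|^2)-\log^+|x|$ lies in $[0,1]$. Put $\epsilon=r/N<1$ and
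\[
k(x,y)=\frac12\log\frac{1+\epsilon^2}{[x,y]^2+\epsilon^2}=\sum_{a\ge1}\frac1{2a}\left(\frac{1-[x,y]^2}{1+\epsilon^2}\right)^a.
\]
Identify the sphere with the unit sphere in $\Rb^3$. Then $1-[x,y]^2=\frac12(1+x\cdot y)$, so $k(x,y)=\sum_\chi\chi(x)\chi(y)$ for a family of real functions $\chi$. Write $G=G_0+G_1$ with $G_1=k-u(x)-u(y)$. Then
\[
0\le G_0\le\tfrac12\log\bigl(1+\epsilon^2/[x,y]^2\bigr),\qquad\int G_0(x,y)\,d\sigma(y)\le C\epsilon.
\]
For symmetric $B$, both $BM(x)B$ and $M(y)$ are positive semidefinite, so the trace of their product is non-negative. Hence $\mathcal B_{G_0}(A-\Pi')\ge0$. It remains to bound the three terms of $\mathcal B_{G_1}(A-\Pi')$.

Put $T_\chi=\int\chi M$. This is the compression to $\cH$ of multiplication by $\chi$, so $T_\chi^2\le T_{\chi^2}$. Since $k(x,x)$ is constant, it follows that
\[
\mathcal B_{G_1}(A,\Pi')\le\sum_\chi\tr(AT_\chi^2)\le k(x,x)\tr A\le N\log(1/\epsilon)+N.
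\]
Next, $\mathcal B_k(\Pi')\ge0$, and so $\mathcal B_{G_1}(\Pi')\ge-2N$.

Finally, the $G_1$-energy of a measure of mass zero is non-negative. Apply this to $\lambda-\sigma$ for a probability measure $\lambda$. Since $\int G_1\,d\sigma=-\int G_0\,d\sigma$, the $G_1$-energy of $\lambda$ is at least $-C\epsilon$. In an orthonormal basis of $W$, the diagonal entries of $M$ are probability measures and the other entries have mass zero. Therefore
\[
\mathcal B_{G_1}(A)\ge-C\epsilon r\Bigl(\frac N{r+2}\Bigr)^2\ge-CN.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:arch}
If $r\ge N^{23/24}$, then at every archimedean place,
\[
I_v\ge\tfrac16N\log N-4N\log(N/r)-CN.
\]
\end{prop}

\begin{proof}
Substitute \eqref{eq:wick} and \eqref{eq:complete} into \eqref{eq:Iv}, and use the formula for $2\varrho$ in Proposition~\ref{prop:green}(2). The terms $\langle\bar\mu,\nn\rangle$ cancel, leaving
\begin{align*}
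I_v={}&\langle\bar\mu-\nu,\bar\mu-\nu\rangle+\Bigl(\langle\nn,\nn\rangle'-\langle\nn,\nu\rangle+\sum_c\vartheta_c+\kappa N\Bigr)\\
&-\kappa(2N-2N'-4)+2\mathcal B_G(\Pi'')+2\mathcal B_G(A-\Pi').
\end{align*}
The first term is non-negative, and the second is at least $-CN$ by \eqref{eq:constant}. Since $r\le N-4$, we have $0\le2N-2N'-4\le4N/r$. As $\kappa\le2\log N+C$ and $r\ge N^{23/24}$, the third term is at least $-CN$. Lemmas~\ref{lem:flags} and~\ref{lem:far} bound the last two.
\end{proof}

\subsection{The rank bound and its consequences}\label{subsec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $r<N^{23/24}$, the assertion holds for every $C\ge1$. Otherwise sum Propositions~\ref{prop:finite} and~\ref{prop:arch} with the weights $n_v$. The archimedean weights have sum $1$, and $\sum_{v\nmid\infty}n_v\log|6|_v^{-1}=\log6$. Proposition~\ref{prop:global} gives
\[
\frac16N\log N-4N\log\frac Nr-CN\le\frac{4Nh(\nn)}r.
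\]
Dividing by $4N$, we obtain $\log r-\frac{23}{24}\log N-C\le h(\nn)/r$, as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bounds}]
Let $C_0$ be the constant of Theorem~\ref{thm:main}. If $r\ge C_0N^{24/25}$, the logarithm in the theorem is at least $\frac1{600}\log N$. This proves (1), and (2) follows. If $r\ge3C_0N^{23/24}$, the theorem gives $r\le h(\nn)$. The conductor is bounded by the discriminant divisor, whose height is the sum over all places of the logarithmic Mahler measures of $4a_4^3+27a_6^2$. Thus $h(\nn)\le3h(a)+C\log(2n)$, which proves (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:towers}]
Conductor exponents do not increase under base change. In (1), the pullback therefore has conductor degree at most $e^kN$. Since $h(g(x))\ge e\,h(x)-O_g(1)$, the iterated preimages of $\Sigma$ have bounded height. Corollary~\ref{cor:bounds}(2) gives the assertion.

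In (2), the pullback by $t\mapsto t^d$ has conductor degree at most $dN$ and conductor height at most $h(\nn)$. Its rank is at least Euler's function $\varphi(d)$, because the conjugates of the given character also occur. Recall that $\varphi(d)\gg d/\log\log(3d)$. If $d\ge CN^{24}$ with $C$ sufficiently large, then
\[
\varphi(d)\ge C_0(dN)^{23/24}d^{1/600}.
\]
Theorem~\ref{thm:main} now gives $\varphi(d)\log d\le600\,h(\nn)$, and hence $d\ll h(\nn)$.
\end{proof}

\end{document}
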